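# Plurality is stablest at small correlations, and the Frieze–Jerrum algorithm is optimal for large k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Standard Simplex Conjecture for every number $k\ge3$ of sets, in every dimension, for correlations $-c\,k^{-1/2}(\log k)^{-3/2}\le\rho\le c\,k^{-1}(\log k)^{-2}$. It was not previously known for any $k\ge4$ and $0<|\rho|<1$. For large $k$ our range contains $[-\frac1{k-1},0)$. For all but finitely many $k$, this settles the negative-correlation half of the Plurality is Stablest Conjecture and shows, under the Unique Games Conjecture, that the Frieze–Jerrum ratio is the exact approximation threshold of Max-$k$-Cut. The proof adapts a rigidity argument of Goldman and Merlet for Bose–Einstein condensates.

## 1. Introduction

A *partition* is a measurable map $f:\mathbb R^n\to\Delta_k$, where $\Delta_k\subset\mathbb R^k$ is the probability simplex. Partitions into sets are the maps with values in $\{e_1,\dots,e_k\}$. Let $X,\tilde X$ be jointly Gaussian standard vectors in $\mathbb R^n$ with cross-covariance $\rho I$. The *noise stability* of $f$ is
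$$S_\rho(f)=\mathbb E\,[f(X)\cdot f(\tilde X)].$$
We call $f$ *balanced* if $\mathbb Ef(X)=\mathbf 1/k$.

Let $\Pi$ be the orthogonal projection of $\mathbb R^k$ onto $H=\mathbf 1^\perp$. For $n\ge k-1$, let $\mathcal U$ be the set of $k\times n$ matrices with $UU^T=\Pi$. The *standard simplex partitions* are
$$f^U(x)=e_{\arg\max_i (Ux)_i},\qquad U\in\mathcal U .$$
Write $\Lambda_k(\rho)$ for their common noise stability.

**Standard Simplex Conjecture** (Isaksson–Mossel [IM]). *If $\rho>0$, then $S_\rho(f)\le\Lambda_k(\rho)$ for every balanced $f$. If $\rho<0$, then $S_\rho(f)\ge\Lambda_k(\rho)$ for every $f$.*

Its discrete form is the Plurality is Stablest Conjecture of Khot, Kindler, Mossel and O'Donnell [KKMO]. The case $\rho=-1/(k-1)$ governs the approximability of Max-$k$-Cut.

### Previous results

* For $k=2$ the statement is Borell's theorem [Bo], which yields Majority is Stablest [MOO].
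* For $k=3$, small positive correlations were treated by Heilman [H1] and, independently of dimension, by Heilman and Tarter [HT]. After [H2], the best result is Heilman's [H3]. It covers $-1/2\le\rho\le2/5$ and gives sharp hardness for Max-3-Cut.
* For $k\ge4$ the conjecture is recorded as open in [H3, H4]. Only the two limiting problems were solved. The limit $\rho\to1$ is the Gaussian multi-bubble theorem of Milman and Neeman [MN]. The limit $\rho\to0$ is a first-moment inequality, which follows from the recent spherical inequality of Lu, Wang, Xia and Zhang [LWXZ]; see also [MB].
* For Max-$k$-Cut, the Frieze–Jerrum algorithm [FJ] has ratio
$$\alpha_k=\inf_{-1/(k-1)\le\rho<1}\ \frac k{k-1}\,\frac{1-\Lambda_k(\rho)}{1-\rho}.$$
The Unique Games hardness bound $1-\frac1k+(2+o(1))\frac{\log k}{k^2}$ of [KKMO] matches this only asymptotically. Raghavendra [Ra] characterizes the threshold as an integrality gap but does not identify it.

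### New results

**Theorem 1.** *There are absolute constants $c_*,C>0$ with the following property. Let $k\ge3$, $n\ge k-1$, and*
$$-\frac{c_*}{\sqrt k\,(\log k)^{3/2}}\ \le\ \rho\ \le\ \frac{c_*}{k(\log k)^2},\qquad\rho\ne0. \tag{1}$$

*(a) If $\rho>0$, then $S_\rho(f)\le\Lambda_k(\rho)$ for every balanced partition $f$.*

*(b) If $\rho<0$, then $S_\rho(f)\ge\Lambda_k(\rho)$ for every partition $f$.*

*In both cases equality holds only for standard simplex partitions, up to null sets. Moreover, every balanced $f$ satisfies*
$$\min_{U\in\mathcal U}\sum_i\big(\mathbb E|f_i-f_i^U|\big)^2\le \frac{Ck}{|\rho|}\,\big|S_\rho(f)-\Lambda_k(\rho)\big|. \tag{2}$$

Inequalities (a) and (b) extend to $n<k-1$ by adding dummy variables.

For the discrete statement, let $x$ be uniform in $[k]^N$. Obtain $x'$ by changing coordinates independently, with $\mathbb P(x_l'=j\mid x_l=i)=\rho 1_{\{i=j\}}+(1-\rho)/k$. The influences of $F:[k]^N\to\Delta_k$ are the numbers $\mathbb E\operatorname{Var}_{x_l}F_j$. For the plurality function, $\mathbb E[F(x)\cdot F(x')]\to\Lambda_k(\rho)$ as $N\to\infty$.

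**Corollary 2 (Plurality is Stablest).** *Let $k\ge3$, and let $\rho\ge-1/(k-1)$ satisfy (1). For every $\varepsilon>0$ there is $\tau>0$ such that every $F$ with all influences at most $\tau$ satisfies:*

* *$\mathbb E[F(x)\cdot F(x')]\ge\Lambda_k(\rho)-\varepsilon$ if $\rho<0$;*
* *$\mathbb E[F(x)\cdot F(x')]\le\Lambda_k(\rho)+\varepsilon$ if $\rho>0$ and $\mathbb EF=\mathbf 1/k$.*

*There is an absolute $k_0$ such that, for $k\ge k_0$, this covers the whole negative range $[-\frac1{k-1},0)$.*

**Corollary 3 (Max-$k$-Cut).** *Assume the Unique Games Conjecture. For every $k\ge k_0$ and $\varepsilon>0$, it is NP-hard to approximate Max-$k$-Cut within $\alpha_k+\varepsilon$.*

A proof of the Unique Games Conjecture is given in the preprint [OA]; with it, Corollary 3 is unconditional. The constants $c_*$ and $k_0$ are effective, but we have not computed them. We do not settle Max-$k$-Cut for $4\le k<k_0$, or the conjecture outside the range (1).

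### Method

Goldman and Merlet [GM, Theorem 1.4] show that the ball *exactly* minimizes "weighted perimeter $+\ \xi\cdot$ bulk energy" for large finite $\xi$, although it need not minimize the perimeter. The bulk term is quadratically stable, and the perimeter is at worst quadratically unstable, so the first wins.

We apply this scheme to the Hermite expansion of $S_\rho$. The degree-one term is the bulk energy, and we prove its quadratic stability in §3. In §§4–5 we bound the instability of the higher-degree terms. In place of the regularity theory used in [GM], we combine their bathtub argument with hypercontractivity.

The stability estimate loses a factor $k$, so this scheme alone stops just short of $\rho=-1/(k-1)$. For $\rho<0$ we avoid the loss in degree two by using a stochastic domination theorem.

Besides classical Gaussian facts, Theorem 1 uses two results.

**Theorem A** (Milman–Neeman [MN, Theorem 1.1]). *Among partitions of $\mathbb R^{k-1}$ into $k$ sets of prescribed positive Gaussian measures, the total Gaussian area of the interfaces is minimized by a translate of a standard simplex partition.*

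**Theorem B** (Mulgund [Mu, Theorem 1.1]). *For unit vectors $v_1,\dots,v_k$, the variable $\max_i v_i\cdot X$ is stochastically dominated by the same maximum for unit vectors with all pairwise inner products $-1/(k-1)$.*

Perturbing from $\rho=0$ goes back to [H1]. The support functional in §3 has a spherical counterpart in [LWXZ]. I also recall Theorem A being combined with a covariance deformation to bound the first moments of four equal cells, but cannot supply a reference.

## 2. Notation and estimates for the simplex

The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $\varphi,\Phi$ for the standard normal density and distribution function, and $\operatorname{avg}$ for the average over pairs $i<j$. Matrix norms are Hilbert–Schmidt. Brackets $\langle\cdot,\cdot\rangle$ denote the Gaussian $L^2$ inner product. Put
$$L=\log k,\qquad \kappa=\frac1{10L},\qquad q=\frac{1+\kappa}{1-\kappa}\le\frac{11}9,\qquad r=|\rho| .$$

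Let $P_d$ be the projection onto Hermite degree $d$, and let $W_d(u)=\|P_du\|_2^2$. Let $T_\rho=\sum_d\rho^dP_d$ be the Ornstein–Uhlenbeck operator. Define
$$\mathcal K_j=\sum_{d\ge j}\rho^{d-1}P_d,\qquad K_j(u)=\langle u,\mathcal K_ju\rangle,\qquad \beta(f)=|\mathbb Ef-\mathbf 1/k| .$$
Then every partition satisfies
$$S_\rho(f)=\tfrac1k+\beta(f)^2+\rho K_1(f). \tag{3}$$

We measure perturbations in the norm $N(u)=\|T_{\sqrt\kappa}u\|_2$, so $N(u)^2=\sum_d\kappa^dW_d(u)$. By positivity, $N(u)\le N(|u|)$, where the absolute value is taken coordinatewise. For scalar $u$, hypercontractivity gives $N(u)\le\|u\|_{1+\kappa}$. Since $2/(1+\kappa)=1+1/q$ and $k^{1-1/q}\le2$,
$$N(u)^2\le(\mathbb Eu)^{1+1/q}\quad(0\le u\le1),\qquad t^{1/q}\le2\max(t,1/k)\quad(t\ge0). \tag{4}$$

Let $Z$ be standard Gaussian in $\mathbb R^k$, and set
$$a=\frac{\mathbb E\max_iZ_i}{k-1}\asymp\frac{\sqrt L}k,\qquad a_0=a\sqrt{1-1/k}.$$
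For a partition $f$, let $M(f)=\mathbb E[f(X)X^T]$. Its rows $z_i=\mathbb E[f_i(X)X]$ sum to zero, and $W_1(f)=\|M(f)\|^2$. By symmetry, $M(f^U)=aU$. Hence
$$W_1^*:=W_1(f^U)=(k-1)a^2=ka_0^2\asymp L/k .$$

Translates of the simplex are described by $\Psi(y)=\mathbb E\max_i(y_i+Z_i)$. Its gradient $\pi(y)$ is the law of $\arg\max(y+Z)$. Its Hessian is $\sum_{i<j}w_{ij}(y)(e_i-e_j)(e_i-e_j)^T$, where
$$w_{ij}(y)=\int_{\mathbb R}\varphi(t-y_i)\varphi(t-y_j)\prod_{l\ne i,j}\Phi(t-y_l)\,dt>0 .$$
For $p$ in the interior of $\Delta_k$, the function $\Psi(y)-p\cdot y$ is coercive on $H$. Thus $\pi$ is a diffeomorphism from $H$ onto that interior.

Gaussian integration by parts gives
$$2\sum_{i<j}w_{ij}(y)=\Delta\Psi(y)=\mathbb EZ_{\arg\max(y+Z)}\le\mathbb E\max_iZ_i,$$
with equality at $y=0$. So the functions $\omega_{ij}=kw_{ij}/a$ satisfy
$$\omega_{ij}(0)=1,\qquad\operatorname{avg}\omega_{ij}(y)\le1. \tag{5}$$

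**Lemma 4.** *(i) One can write $\pi_i(y)-\pi_j(y)=a(y_i-y_j)\mu_{ij}(y)$, where*
$$\mu_{ij}(y)\ge\exp\big(-C\sqrt L\,\|y\|_\infty-|y|^2/2\big)\quad\text{for all }y. \tag{6}$$
*There are linear forms $\lambda_{ij}$ with $|\lambda_{ij}(y)|\le C\sqrt L\|y\|_\infty$ such that*
$$|\mu_{ij}(y)-1-\lambda_{ij}(y)|\le CL\|y\|_\infty^2\quad\text{if }\|y\|_\infty\le L^{-1/2}. \tag{7}$$

*(ii) There is an absolute $\varepsilon_0\in(0,1/4]$ such that, if $p\in\Delta_k$ and $\max_i|kp_i-1|\le2\varepsilon_0$, then $y=\pi^{-1}(p)$ satisfies*
$$\operatorname{avg}(\omega_{ij}(y)-1)^2\le Ck\,|p-\mathbf 1/k|^2 .$$

*Proof.* We first bound the derivatives of $\omega_{ij}$ for $\|y\|_\infty\le L^{-1/2}$. Consider a partial derivative of $w_{ij}$ of order $m\in\{1,2\}$ involving exactly $\nu-2$ distinct variables other than $y_i,y_j$. Its integrand has $k-\nu$ factors $\Phi$. The other $\nu\le4$ factors are derivatives of $\varphi$, of total order $m+2-\nu$.

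With $s=t+L^{-1/2}$, we have $\Phi(t-y_l)\le\Phi(s)$ and
$$|\varphi^{(b)}(t-y_l)|\le C(1+|s|)^be^{2|s|/\sqrt L}\varphi(s)\qquad(b\le2).$$
Apply $\varphi(s)\le C(1+|s|)(1-\Phi(s))$ to $\nu-1$ of these factors. The derivative is then bounded in absolute value by
$$C\int(1+|s|)^{m+1}e^{8|s|/\sqrt L}\,\varphi\,(1-\Phi)^{\nu-1}\Phi^{k-\nu}\,ds .$$
The function $\varphi(1-\Phi)^{\nu-1}\Phi^{k-\nu}$ is at most $Ck^{-\nu}$ times the density of the $\nu$-th largest $Z_l$. Also $\|Z\|_\infty/\sqrt L$ is subgaussian, uniformly in $k$. So the integral is at most $Ck^{-\nu}L^{(m+1)/2}$, and the corresponding derivative of $\omega_{ij}$ is at most $CL^{m/2}k^{2-\nu}$.

Summing over coordinates gives $\|\nabla\omega_{ij}(0)\|_{\ell^1}\le C\sqrt L$ and
$$|\omega_{ij}(y)-1|\le C\sqrt L\Big(|y_i|+|y_j|+\frac1k\sum_l|y_l|\Big),\qquad |\omega_{ij}(y)-1-\nabla\omega_{ij}(0)\cdot y|\le CL\|y\|_\infty^2. \tag{8}$$

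For arbitrary $y$, $e^{|y|^2/2}\omega_{ij}(y)$ is the mean of $e^{y\cdot z}$ under the normalized Gaussian surface measure on $\{z_i=z_j=\max_l z_l\}$. Jensen's inequality gives
$$\omega_{ij}(y)\ge\exp\big(\nabla\omega_{ij}(0)\cdot y-|y|^2/2\big). \tag{9}$$

(i) Let $y^t$, $0\le t\le1$, be the segment from $y$ to the vector obtained by exchanging $y_i$ and $y_j$. Integrating the Hessian of $\Psi$ along this segment gives the stated formula, with
$$\mu_{ij}(y)=\frac1{2k}\int_0^1\Big(4\omega_{ij}+\sum_{l\ne i,j}(\omega_{il}+\omega_{jl})\Big)(y^t)\,dt .$$
This is an average of values of the functions $\omega$. Each $y^t$ is linear in $y$, with $\|y^t\|_\infty\le\|y\|_\infty$ and $|y^t|\le|y|$. So (6) and (7) follow from (9) and (8).

(ii) Choose an absolute $c_1\le1$ such that all $\omega_{ij}\ge1/2$ on the cube $\mathcal C=\{\|y\|_\infty\le c_1L^{-1/2}\}$. Then all $\mu_{ij}\ge1/2$ there too. For $y\in H\cap\partial\mathcal C$,
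$$k\big(\max_i\pi_i(y)-\min_i\pi_i(y)\big)\ge\tfrac12kac_1L^{-1/2}\ge c_2>0 .$$
Take $4\varepsilon_0<c_2$. The preimage under $\pi$ of the segment from $\mathbf 1/k$ to $p$ starts at $0$ and cannot meet $\partial\mathcal C$. Hence $y=\pi^{-1}(p)\in\mathcal C$.

On $\mathcal C$ we have $\nabla^2\Psi\ge a\Pi/2$, so $|y|\le2|p-\mathbf 1/k|/a$. By (8), $\operatorname{avg}(\omega_{ij}(y)-1)^2\le CL|y|^2/k$, and the claim follows. ∎

## 3. Stability of the degree-one term

**Proposition 5.** *Let $f$ be a partition with $\mathbb Ef=p=\pi(y)$, where $y\in H$. For all $v_1,\dots,v_k\in\mathbb R^n$,*
$$\sum_iv_i\cdot z_i\le\sqrt2\sum_{i<j}w_{ij}(y)\,|v_i-v_j| .$$

*Proof.* Let $\mathbf d=(d_{ij})$ be the array of distances between $k$ points $v_i$ of a Euclidean space. The Gram matrix of the centered points is $G=-\frac12\Pi(d_{ij}^2)\Pi$. Define
$$F(G,b)=\mathbb E\max_i\big((G^{1/2}Z)_i+b_i\big)-b\cdot p,\qquad\Theta(\mathbf d)=\min_{b\in H}F(G,b).$$
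The minimum exists by coercivity. The function $\Theta$ is continuous and homogeneous of degree one. For every $b$,
$$\sum_iv_i\cdot z_i=\mathbb E\sum_if_i(X)(v_i\cdot X+b_i)-b\cdot p\le F(G,b).$$
It therefore suffices to bound $\Theta(\mathbf d)$.

Call $\mathbf d$ nondegenerate if $G$ is positive definite on $H$. This is an open condition on the $\binom k2$ distances. For such $\mathbf d$, realize the points in $\mathbb R^{k-1}$ and consider the cells on which $v_i\cdot x+b_i$ is maximal. Let $\sigma_{ij}>0$ be the Gaussian areas of their interfaces. Then $F$ is smooth, and
$$\nabla_b^2F=\sum_{i<j}\frac{\sigma_{ij}}{d_{ij}}(e_i-e_j)(e_i-e_j)^T$$
is positive definite on $H$. So the minimizing $b$ depends smoothly on $\mathbf d$, and its cells have measures $p_i$.

We now use the heat equation $\nabla_GF=\frac12\nabla_b^2F$ and the identity $(e_i-e_j)^TG(e_i-e_j)=d_{ij}^2$. They give
$$\frac{\partial\Theta}{\partial d_{ij}}=\sigma_{ij}(\mathbf d),$$
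where the areas are evaluated at the minimizing $b$.

Let $\mathbf u$ be the array with all distances equal to $1$. Its cells form a translated standard simplex partition, with $b=y/\sqrt2$ and $\sigma_{ij}(\mathbf u)=\sqrt2w_{ij}(y)$. Theorem A and Euler's identity give, for every nondegenerate $\mathbf d$,
$$\sum_{i<j}\sigma_{ij}(\mathbf d)\ge\sum_{i<j}\sigma_{ij}(\mathbf u)=\Theta(\mathbf u). \tag{10}$$

Now let $\mathbf d$ be any Euclidean distance array and $t>0$. By Schoenberg's classical theorem, $(\sqrt{d_{ij}})$ is also a Euclidean distance array. Since $(d_{ij}+t)^2=d_{ij}^2+2td_{ij}+t^2$, an orthogonal sum of three configurations shows that $\mathbf d+t\mathbf u$ is Euclidean and nondegenerate.

By (10), $\Theta(\mathbf d+t\mathbf u)-t\Theta(\mathbf u)$ is nondecreasing in $t$. Therefore
$$\Theta(\mathbf d)\le\lim_{t\to\infty}t\big[\Theta(\mathbf u+\mathbf d/t)-\Theta(\mathbf u)\big]=\sum_{i<j}\sigma_{ij}(\mathbf u)\,d_{ij}.\qquad∎$$

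**Proposition 6.** *There is an absolute $C_0$ with the following property. Let $g$ be a partition with $\max_i|k\mathbb Eg_i-1|\le2\varepsilon_0$, and let $z_i$ be the rows of $M(g)$. Put*
$$\mathcal E(g)=W_1^*-W_1(g)+C_0L\,\beta(g)^2 .$$
*Then $\mathcal E(g)\ge0$, and*
$$\min_{U\in\mathcal U}\|M(g)-aU\|^2\le Ck\,\mathcal E(g), \tag{11}$$
$$\sum_i(a_0-|z_i|)\le C\,\mathcal E(g)/a. \tag{12}$$

*Proof.* Write $M=M(g)$, $\mathcal E=\mathcal E(g)$, $\omega_{ij}=\omega_{ij}(\pi^{-1}(\mathbb Eg))$ and $d_{ij}=|z_i-z_j|/(\sqrt2a)$. Since $\sum_i z_i=0$, we have $W_1(g)=W_1^*\operatorname{avg}d_{ij}^2$. Proposition 5 with $v_i=z_i$ says that
$$\operatorname{avg}d_{ij}^2\le\operatorname{avg}\omega_{ij}d_{ij}.$$
Average the identity
$$1-d^2=(d-1)^2+2(\omega d-d^2)+2(1-\omega)-2(\omega-1)(d-1)$$
over pairs and use (5). This gives
$$1-\operatorname{avg}d_{ij}^2\ge\tfrac12\operatorname{avg}(d_{ij}-1)^2-2\operatorname{avg}(\omega_{ij}-1)^2 .$$
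Multiply by $W_1^*\le CL/k$ and apply Lemma 4(ii). For a suitable $C_0$,
$$\mathcal E\ge\tfrac12W_1^*\operatorname{avg}(d_{ij}-1)^2. \tag{13}$$

By (4), $|z_i|^2\le\kappa^{-1}N(g_i)^2\le CL/k^2$, so $d_{ij}\le C$. Let $B$ be the matrix with zero diagonal and off-diagonal entries $d_{ij}^2-1$. Then
$$MM^T-a^2\Pi=-a^2\,\Pi B\Pi,\qquad a^2\|B\|^2\le Ck\,\mathcal E,$$
where the inequality follows from (13).

Since $n\ge k-1$, there is a polar decomposition $M=(MM^T)^{1/2}U$ with $U\in\mathcal U$. Applying $|s-a|\le|s^2-a^2|/a$ to the singular values gives
$$\|M-aU\|\le a^{-1}\|MM^T-a^2\Pi\|\le a\|B\| .$$
This proves (11).

Because $B$ has zero diagonal,
$$(\Pi B\Pi)_{ii}=-\frac2k\sum_jB_{ij}+\frac1{k^2}\sum_{j,l}B_{jl}.$$
By Cauchy–Schwarz, $\sum_i(\Pi B\Pi)_{ii}^2\le C\|B\|^2/k$. Since $|z_i|^2-a_0^2=-a^2(\Pi B\Pi)_{ii}$, it follows that $\sum_i(|z_i|-a_0)^2\le C\mathcal E$. Finally,
$$2a_0\sum_i(a_0-|z_i|)=W_1^*-W_1(g)+\sum_i(|z_i|-a_0)^2\le C\mathcal E,$$
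which is (12). ∎

## 4. A bathtub estimate

In this section and the next, fix $U\in\mathcal U$ and write
$$f^*=f^U,\qquad Y=UX,\qquad v_i^*=\sqrt{\tfrac k{k-1}}\,U^Te_i,\qquad\xi_i=v_i^*\cdot X .$$
The $v_i^*$ are unit vectors forming a regular simplex, and $P_1f^*=aY$.

For a given $i$, let $X'=X-\xi_iv_i^*$ and $Y'=UX'$. Both are independent of $\xi_i$. We have
$$Y_i-\max_{j\ne i}Y_j=\sqrt{\tfrac k{k-1}}\,(\xi_i-\tau_i),\qquad\tau_i:=\sqrt{\tfrac{k-1}k}\,\max_{j\ne i}Y'_j .$$
Here $0\le\tau_i\le\|Y'\|_\infty$, because $Y'\in H$ and $Y_i'=0$. Thus $f_i^*=1_{\{\xi_i>\tau_i\}}$ and
$$\mathbb E\varphi(\tau_i)=\mathbb E[f_i^*\xi_i]=a_0. \tag{14}$$

The *loss* of a partition $f$ is $\ell_f=\max_iY_i-f(X)\cdot Y\ge0$. At a point where $Y_i$ is the largest coordinate, every $u\in\mathbb R^k$ satisfies
$$u\cdot(f-f^*)=-\sum_jf_j\,(u_i-u_j),\qquad\text{and}\qquad\ell_f=\sum_jf_j\,(Y_i-Y_j). \tag{15}$$
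Treating the largest coordinate and the other coordinates separately gives
$$\sum_i|f_i-f_i^*|\,|\xi_i-\tau_i|\le2\ell_f. \tag{16}$$

For $R>0$, let $\Omega=\{\|Y\|_\infty\le R\}$.

**Lemma 7.** *Let $f$ be a partition.*

*(a) If $\mathbb Ef_i\le2/k$ for all $i$, then $N(|f-f^*|)^2\le Ca\,\mathbb E\ell_f$.*

*(b) If $f=f^*$ on $\Omega$, then $N(|f-f^*|)^2\le Ck^2e^{-R^2/40}\,a\,\mathbb E\big[\ell_f\,e^{-\|Y\|_\infty^2/100}\big]$.*

*Proof.* Let $\theta=1$ in case (a), and $\theta=e^{-\|Y\|_\infty^2/100}$ in case (b). Fix $i$, use the coordinates $(\xi_i,X')=(t,x')$, and put
$$\tau=\tau_i,\qquad u=|f_i-f_i^*|,\qquad I=\mathbb E\big[u\theta\,|\xi_i-\tau|\big].$$
Split $u=u_1+u_2$, where $u_1$ is the restriction of $u$ to $\{|\xi_i-\tau|\le L^{-1/2}\}$. By (4) and Hölder's inequality,
$$N(u_2)^2\le\mathbb E[u_2\theta]\,\big(\mathbb E[u_2\theta^{-q}]\big)^{1/q}\le\sqrt L\,\big(\mathbb E[u\theta^{-q}]\big)^{1/q}\,I. \tag{17}$$

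To bound $u_1$, let $\Gamma(x')\ge0$ be a measurable function such that
$$e^{\kappa(s^2+t^2)/2}\varphi(s)\le\Gamma(x')\,\theta(t,x')\quad\text{whenever }u_1(s,x')u_1(t,x')>0 .$$
Let $\phi(x')$ be the one-dimensional $N$-norm of $u_1(\cdot,x')$. The Mehler kernel of $T_\kappa$ with respect to Gaussian measure is at most $Ce^{\kappa(s^2+t^2)/2}$. By symmetry in $s$ and $t$,
$$\begin{aligned}\phi(x')^2&\le C\iint_{|s-\tau|\le|t-\tau|}u_1(s,x')u_1(t,x')\,e^{\kappa(s^2+t^2)/2}\varphi(s)\varphi(t)\,ds\,dt\\&\le C\,\Gamma(x')\int u\,\theta\,|t-\tau|\,\varphi(t)\,dt .\end{aligned}$$
Now apply Minkowski's inequality, hypercontractivity in $x'$, and Hölder's inequality with $2/(1+\kappa)=1+1/q$:
$$N(u_1)^2\le\|T_{\sqrt\kappa}\phi\|_2^2\le\|\phi\|_{1+\kappa}^2\le C\|\Gamma\|_q\,I. \tag{18}$$

*Case (a).* Here $\mathbb Eu\le3/k$, so the right side of (17) is at most $CaI$. For $s,t$ within $L^{-1/2}$ of $\tau$,
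$$e^{\kappa(s^2+t^2)/2}\varphi(s)\le Ce^{\kappa\tau^2+2\tau/\sqrt L}\varphi(\tau)\le C\big(\varphi(\tau)+1/k\big). \tag{19}$$
Indeed, the middle expression is at most $C\varphi(\tau)$ if $\tau\le2\sqrt L$, and at most $Ce^{-\tau^2/4}\le C/k$ otherwise.

Take $\Gamma$ to be the right side of (19). By (14) and (4), $\|\varphi(\tau)\|_q\le a_0^{1/q}\le Ca$. Hence $N(u)^2\le CaI$.

*Case (b).* Let $\zeta=2\|Y'\|_\infty+1$. Wherever $u_1>0$ we have $R<\|Y\|_\infty\le\zeta$. By (19) we may take $\Gamma=Ce^{\zeta^2/100}1_{\{\zeta>R\}}$.

The coordinates of $Y$ and $Y'$ are centered Gaussians of variance at most one. So both $V=\zeta$ and $V=\|Y\|_\infty$ satisfy $\mathbb Ee^{V^2/20}\le Ck$. Since $q\le11/9$,
$$\big\|e^{V^2/100}1_{\{V>R\}}\big\|_q\le Cke^{-R^2/40}.$$
Now (17) and (18) give $N(u)^2\le Ck\sqrt L\,e^{-R^2/40}I\le Ck^2e^{-R^2/40}aI$.

In both cases, sum over $i$ and use (16). ∎

## 5. The instability of the higher-degree terms

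Let $R=A\sqrt L$, where $A\ge2$ will be chosen in §6. The constants $C$ do not depend on $A$. Throughout this section, $g$ is a partition with
$$g=f^*\ \text{ outside }\Omega,\qquad\max_i|k\mathbb Eg_i-1|\le2\varepsilon_0. \tag{20}$$
Put $h=g-f^*$ and $\delta=a\,\mathbb E\ell_g$. By Lemma 7(a), $N(|h|)^2\le C\delta$.

With $\bar\rho=\rho/\sqrt{1-\rho^2}$, we have $T_\rho f^*(X)=\pi(\bar\rho Y)$. Lemma 4 therefore gives
$$(\mathcal K_1f^*)_i-(\mathcal K_1f^*)_l=a(Y_i-Y_l)\,\frac{\mu_{il}(\bar\rho Y)}{\sqrt{1-\rho^2}}. \tag{21}$$

**Lemma 8.** *If $r\le1/(10AL)$, then for $j=2,3$,*
$$|K_j(g)-K_j(f^*)|\le CA^2r^{j-1}L^j\,\delta .$$

*Proof.* We have $K_j(g)-K_j(f^*)=2\langle\mathcal K_jf^*,h\rangle+K_j(h)$. Since $r\le\kappa$,
$$|K_j(h)|\le r^{j-1}\kappa^{-j}N(h)^2\le Cr^{j-1}L^j\delta .$$

On $\Omega$ we have $\|\bar\rho Y\|_\infty\le L^{-1/2}$. By (7), the fraction in (21) equals
$$1+\rho\lambda_{il}(Y)+O(r^2A^2L^2),\qquad\text{with }|\lambda_{il}(Y)|\le CAL .$$
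The Taylor coefficients of $\rho\mapsto T_\rho f^*(x)$ at $0$ are the $P_df^*(x)$. So the first two terms above are the contributions of $P_1f^*$ and $\rho P_2f^*$. Hence on $\Omega$,
$$|(\mathcal K_jf^*)_i-(\mathcal K_jf^*)_l|\le C(ArL)^{j-1}a\,|Y_i-Y_l| .$$
Since $h$ vanishes outside $\Omega$, (15) gives $|\langle\mathcal K_jf^*,h\rangle|\le C(ArL)^{j-1}\delta$. ∎

We can control $\delta$ only through (11), which costs a factor $k$. The following one-sided estimate avoids this cost in degree two.

**Lemma 9.** $\quad W_2(f^*)-W_2(g)\le CAL\,\mathcal E(g)+CW_1(h)/k$.

*Proof.* The rows $z_i$ of $M(g)$ lie in a subspace of dimension $k-1$. Choose unit vectors $v_i$ in that subspace with $z_i=|z_i|v_i$. Let $J$ be a random index with conditional law $g(X)$ given $X$. Put
$$V=v_J\cdot X,\qquad V_*=\max_i\xi_i .$$
Then $\mathbb EV=\sum_i|z_i|$ and $\mathbb EV_*=ka_0$.

*Step 1: reduction to second moments.* Let $\psi_i=(v_i\cdot X)^2-1$ and $\bar\psi=\frac1k\sum_i\psi_i$. The Gram matrix of the $v_i$ has trace $k$ and rank at most $k-1$. Therefore
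$$\sum_i\|\psi_i-\bar\psi\|_2^2=2k-\frac2k\sum_{i,j}(v_i\cdot v_j)^2\le\frac{2k(k-2)}{k-1}=:\Sigma .$$
Equality holds for the functions $\psi_i^*$ built in the same way from the $v_i^*$.

A quadratic form on $H$ invariant under the permutations fixing $i$ is a combination of $y_i^2$ and $|y|^2$. Together with symmetry and $\sum_iP_2f_i^*=0$, this shows that $P_2f_i^*=b(\psi_i^*-\bar\psi^*)$ for some constant $b$. Pairing with $\psi_i^*-\bar\psi^*$ and summing over $i$ gives
$$b\,\Sigma=\mathbb EV_*^2-1=k\,\mathbb E[\tau_1\varphi(\tau_1)]\ge0 .$$
Since $\mathbb EV_*^2\le CL$, we get $0\le b\le CL/k$.

Expanding $\sum_i\|P_2g_i-b(\psi_i-\bar\psi)\|_2^2\ge0$ gives $W_2(g)\ge2b(\mathbb EV^2-1)-b^2\Sigma$. For $g=f^*$ this is an equality. Hence
$$W_2(f^*)-W_2(g)\le2b\,(\mathbb EV_*^2-\mathbb EV^2). \tag{22}$$

*Step 2: stochastic domination.* Since $V\le\max_iv_i\cdot X$, Theorem B shows that $V_*$ stochastically dominates $V$. Let $\chi(t)=(t-2R)_+^2$. The function $4Rt-t^2+\chi(t)$ is nondecreasing, so
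$$\mathbb EV_*^2-\mathbb EV^2\le4R\,(\mathbb EV_*-\mathbb EV)+\mathbb E\chi(V_*)-\mathbb E\chi(V). \tag{23}$$
By (12), the first term on the right contributes at most $CbR\,\mathcal E(g)/a\le CAL\,\mathcal E(g)$ to (22).

*Step 3: the tail.* By convexity of $\chi$,
$$\mathbb E\chi(V)\ge\sum_i\mathbb E\Big[g_i\,\big\{\chi(\xi_i)+\chi'(\xi_i)(v_i-v_i^*)\cdot X\big\}\Big].$$
The expression in braces vanishes on $\Omega$, because $\xi_i\le2R$ there. By (20), we may replace $g_i$ by $f_i^*$.

By symmetry, $\mathbb E[f_i^*\chi'(\xi_i)X]=\vartheta v_i^*$, where
$$0\le\vartheta\le2\,\mathbb E\big[\xi_1^21_{\{\xi_1>2R\}}\big]\le Ce^{-R^2}\le Ck^{-4}.$$
Moreover, $(v_i-v_i^*)\cdot v_i^*=-\frac12|v_i-v_i^*|^2$ and $a_0|v_i-v_i^*|\le2|z_i-a_0v_i^*|$. Therefore
$$\mathbb E\chi(V_*)-\mathbb E\chi(V)\le\frac\vartheta2\sum_i|v_i-v_i^*|^2\le\frac{2\vartheta}{a_0^2}\,W_1(h).$$
Since $b/a_0^2\le Ck$, this contributes at most $Ck^{-3}W_1(h)$ to (22). ∎

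## 6. Proof of Theorem 1

**Proposition 10.** *If $c_*$ is small enough, the following holds for all $\rho$ satisfying (1). For every partition $f$ with $\max_i|k\mathbb Ef_i-1|\le\varepsilon_0$, there is $U\in\mathcal U$ such that*
$$K_1(f)-K_1(f^U)\le2C_0L\,\beta(f)^2-\frac ck\sum_i\big(\mathbb E|f_i-f_i^U|\big)^2 .$$

*Proof.* We choose the absolute constant $A$ large first, and then $c_*\le1$ small.

Let $U$ minimize $\|M(f)-aU\|$, and use the notation of §§4–5. Let $g$ equal $f$ on $\Omega$ and $f^*$ elsewhere. Write
$$f=f^*+h+\tilde h,\qquad h=g-f^*,\qquad\tilde h=f-g .$$
For large $A$ we have $\mathbb P(\Omega^c)\le2k^{1-A^2/2}\le\varepsilon_0/k$ for all $k\ge3$. So $g$ satisfies (20).

*Step 1: the outer perturbation.* Put $D=-\langle\mathcal K_1f^*,\tilde h\rangle$. By (1), $r\sqrt k\le c_*$. For small $c_*$, estimate (6) and the bound $|Y|^2\le k\|Y\|_\infty^2$ show that the fraction in (21) is everywhere at least $\frac12e^{-\|Y\|_\infty^2/100}$. By (15),
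$$D\ge\frac a2\,\mathbb E\big[1_{\Omega^c}\,\ell_f\,e^{-\|Y\|_\infty^2/100}\big]\ge0 .$$
Lemma 7(b), applied to the partition $f^*+\tilde h$, gives
$$N(|\tilde h|)^2\le\eta D,\qquad\eta=Ck^{2-A^2/40}. \tag{24}$$
Take $A$ so large that $10L\eta\le1$ for all $k\ge3$. Then $W_1(\tilde h)\le D$.

We will compare every error term with the nonnegative quantity
$$Q=\mathcal E(g)+D .$$

*Step 2: the inner perturbation.* By the choice of $U$ and the triangle inequality,
$$W_1(h)^{1/2}=\|M(g)-aU\|\le\min_{U'\in\mathcal U}\|M(g)-aU'\|+2W_1(\tilde h)^{1/2}.$$
Also $W_1(g)=W_1^*-2\delta+W_1(h)$, so $2\delta\le\mathcal E(g)+W_1(h)$. With (11) and Lemma 7(a), these inequalities give
$$W_1(h)+\delta+N(|h|)^2\le CkQ. \tag{25}$$

*Step 3: the higher-degree terms.* If $\rho>0$, Lemma 8 with $j=2$ and (25) give
$$K_2(g)-K_2(f^*)\le CA^2\,rL^2k\,Q .$$
If $\rho<0$, write $K_2=-rW_2+K_3$. Then Lemma 9, Lemma 8 with $j=3$, and (25) give
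$$K_2(g)-K_2(f^*)\le CA^2\,(rL+r^2L^3k)\,Q .$$
By (1), both bounds are at most $CA^2c_*Q$. Since $K_1=W_1+K_2$,
$$K_1(g)-K_1(f^*)\le-\mathcal E(g)+C_0L\,\beta(g)^2+CA^2c_*Q. \tag{26}$$

*Step 4: conclusion.* Since $r\le\kappa$, we have $|\langle u,\mathcal K_1u'\rangle|\le\kappa^{-1}N(u)N(u')$ for all $u,u'$. By (24) and (25),
$$K_1(f)-K_1(g)=-2D+2\langle h,\mathcal K_1\tilde h\rangle+K_1(\tilde h)\le-2D+CL\sqrt{k\eta}\;Q. \tag{27}$$
By (24) we also have $\beta(g)^2\le2\beta(f)^2+2\eta Q$. Adding (26) and (27) yields
$$K_1(f)-K_1(f^*)\le2C_0L\,\beta(f)^2-Q+C\big(L\sqrt{k\eta}+A^2c_*\big)Q .$$

Fix $A$ so that $CL\sqrt{k\eta}\le1/4$ for all $k\ge3$. Then fix $c_*\le1/(10A)$, small enough for Step 1, with $CA^2c_*\le1/4$. The right side is now at most $2C_0L\beta(f)^2-Q/2$. Finally,
$$\sum_i\big(\mathbb E|f_i-f_i^*|\big)^2\le2N(|h|)^2+2N(|\tilde h|)^2\le CkQ .\qquad∎$$

**Proof of Theorem 1.** For balanced $f$ we have $\beta(f)=0$. Proposition 10 and (3) then give part (a), its equality case, and (2) for both signs of $\rho$.

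Now let $\rho<0$. The set of partitions of $\mathbb R^n$ is weakly compact in Gaussian $L^2$, and $T_\rho$ is a compact operator. So $S_\rho$ attains its minimum. Let $f$ be any minimizer and $p=\mathbb Ef$.

We first show that $f$ is nearly balanced. Let $p_i$ and $p_j$ be the largest and smallest entries of $p$, and put $u=f_i-f_j$. Replacing both $f_i$ and $f_j$ by their average changes $S_\rho$ by $-\frac12\langle u,T_\rho u\rangle$. By minimality, $\langle u,T_\rho u\rangle\le0$. Using (4) and $p_i\ge1/k$, we obtain
$$(p_i-p_j)^2\le\sum_{d\ge1}r^dW_d(u)\le\frac r\kappa N(u)^2\le80\,rL\,p_i^2 .$$
Since $rL\le c_*$, after decreasing $c_*$ this gives $\max_l|kp_l-1|\le\varepsilon_0$. We may also assume $2C_0rL\le1$.

Proposition 10 and (3) now give
$$0\ge S_\rho(f)-\Lambda_k(\rho)\ge(1-2C_0rL)\,\beta(f)^2+\frac{cr}k\sum_l\big(\mathbb E|f_l-f_l^U|\big)^2 .$$
Thus $f=f^U$ almost everywhere. Every minimizer is a standard simplex partition, which proves (b) and its equality case. ∎

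## 7. Proof of the corollaries

We use two reductions of Isaksson and Mossel [IM, Theorem 1.10 and the appendix on Max-$q$-Cut]. They apply to one pair $(k,\rho)$ at a time, and are used in this form in [H3]. Suppose the Standard Simplex inequality holds for $(k,\rho)$ in every dimension, where $\rho\ge-1/(k-1)$. Then:

1. The low-influence inequality stated in Corollary 2 holds for $(k,\rho)$.
2. If $\rho=-1/(k-1)$, then under the Unique Games Conjecture it is NP-hard to approximate Max-$k$-Cut within $1-\Lambda_k(\rho)+\varepsilon$, for every $\varepsilon>0$.

Choose $k_0\ge5$ so that $\frac1{k-1}\le c_*k^{-1/2}(\log k)^{-3/2}$ for all $k\ge k_0$. Corollary 2 follows from Theorem 1 and the first reduction.

For Corollary 3, it remains to check that $\alpha_k=1-\Lambda_k(-\frac1{k-1})$ for $k\ge5$. It suffices to show that $(1-\Lambda_k(\rho))/(1-\rho)$ is nondecreasing on $[-\frac1{k-1},1)$.

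On $[0,1)$ this holds because $\Lambda_k(\rho)=\sum_d\rho^dW_d(f^*)$ is convex there and $\Lambda_k(1)=1$. For $-1/4\le\rho\le0$, we have $\Lambda_k(\rho)\le\frac1k+\rho^2<\frac38$ and
$$\Lambda_k'(\rho)\le\sum_{d\text{ odd}}W_d(f^*)=\tfrac14\,\mathbb E|f^*(X)-f^*(-X)|^2\le\tfrac12 .$$
So $(1-\rho)\Lambda_k'(\rho)\le\frac58<1-\Lambda_k(\rho)$, and the derivative of the ratio is positive. Corollary 3 now follows from Theorem 1(b) and the second reduction. ∎
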